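# A proof of the generalised Ringel conjecture for large orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $m$ is large, then any trees with at most $m$ edges each and at most $\binom{2m+1}{2}$ edges in total pack into $K_{2m+1}$.

## 1 Introduction

One of the best known problems on graph decompositions was posed by Ringel in 1963: do $2m+1$ copies of any tree with $m$ edges decompose $K_{2m+1}$? Here graphs *pack* into $G$ if $G$ contains edge-disjoint copies of them, and they *decompose* $G$ if the copies also use every edge. For large $m$ there are two proofs, by Montgomery, Pokrovskiy and Sudakov [MPS] and by Keevash and Staden [KS].

Böttcher, Hladký, Piguet and Taraz [BHPT] conjectured that the trees need not be equal, or even of equal size: any trees with at most $m$ edges each and at most $\binom{2m+1}2$ edges in total should pack into $K_{2m+1}$. This is known for stars [LS]. For large $m$, Joos, Kim, Kühn and Osthus [JKKO] proved it for trees of bounded degree. The strongest result we know, due to Allen, Böttcher, Clemens, Hladký, Piguet and Taraz [A+], allows maximum degree $cm/\log m$. We remove the restriction on degrees.

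**Theorem 1.1.** *There is $n_0$ such that for $n\ge n_0$, any trees with at most $(n-1)/2$ edges each and at most $\binom n2$ edges in total pack into $K_n$.*

One cannot allow $\lceil n/2\rceil+1$ edges per tree, as $n-2$ stars never cover $K_n$.

Our absorber comes from Keevash's short proof of the existence of designs [K]. His idea is to start from a sparse family that solves the decomposition problem only algebraically. Its members are split so that they no longer overlap, and copies of an edge that should cancel are eliminated in pairs by gadgets placed in advance. We apply this recipe to cycles over $\mathbb F_2$, and then make the bare paths of the trees carry these cycles. The surrounding scheme of reserve, absorber, boost, nibble and cover also follows [K] and Delcourt and Postle [DP].

The other difficulty is that different trees may have vertices of very different linear degrees, which cannot be spread evenly over $K_n$. We compensate by embedding the remaining vertices non-uniformly. The division into large stars, leaves and bare paths is as in [MPS, KS], and finishing a packing by orienting edges towards leaves is as in [ABCT, KS].

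Section 2 reduces the theorem to two lemmas, and Section 3 collects tools. For the first lemma we prepare the forests in Section 4, build the absorber in Section 5 and finish in Section 6. The second is proved in Sections 7 and 8.

*Notation.* The vertices of $K_n$ are called *points*, and $V=[n]$. Placing a vertex of a forest $T$ at $u$ uses the *slot* $(T,u)$, so a packing uses no edge or slot twice. The *load* of an object under some random choices is the expected number of times it is used.

We write whp for probability $1-n^{-\omega(1)}$, and take union bounds over polynomially many such events without comment. By *Chernoff bounds* we include the following consequence of Freedman's inequality [F]. If $X_i\in[0,b]$ are revealed in turn and the sum $\mu$ of their conditional means is always at most $M$, then whp $\sum X_i=\mu\pm(\sqrt{bM}+b)\log^2n$.

## 2 The proof modulo two lemmas

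A vertex is *big* if its degree is at least $n^{0.99}$. An edge is *light* if neither end is big.

**Lemma 2.1 (Light case).** *For every $\eta>0$ there is $\delta>0$ such that the following holds for large $n$. Suppose that at most $3n$ forests, each with at most $(1/2+\delta)n$ vertices, have $\binom n2$ edges in total, of which at least $\eta n^2$ are light. Then they decompose $K_n$.*

**Lemma 2.2 (Heavy case).** *There is $\eta>0$ such that the following holds for large $n$. Suppose that some trees with at most $(n-1)/2$ edges each have $\binom n2$ edges in total, of which fewer than $\eta n^2$ are light. Suppose also that any two of them have more than $(n-1)/2$ edges together. Then they decompose $K_n$.*

*Proof of Theorem 1.1.* Add one-edge trees until there are $\binom n2$ edges. While two trees have at most $(n-1)/2$ edges together, glue them at a vertex. At most $2n+1$ trees remain. With $\eta$ from Lemma 2.2, one of the two lemmas applies. ∎

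Lemma 2.1 is proved in five steps.

1. Hold back a few leaves or bare paths, and place a sparse set of *anchors* that cuts the rest into bounded *pieces*.
2. Reserve a sparse random graph $R$, and turn most of the held parts into an absorber for $R$.
3. Boost a random embedding of the pieces until every available edge has load exactly $1$.
4. Embed most pieces by a nibble, and use $R$ to finish the others and cover the missed edges.
5. Absorb what remains of $R$.

## 3 Tools

We write $f(X)=\sum_{x\in X}f(x)$, and $d$ for degree.

**Lemma 3.1 (Orientation [Hak]).** *For integer-valued $f$, a multigraph $H$ has an orientation with out-degrees at most $f$ if and only if $e(X)\le f(X)$ for all $X\subseteq V(H)$.*

If $f(V(H))=e(H)$ then the out-degrees equal $f$, and the condition can be written as $|f(X)-d(X)/2|\le e(X,X^c)/2$.

**Lemma 3.2 (Selection).** *Suppose that each of several tasks makes a random choice using at most $k$ objects, and every object has load at most $1/2k$. Then the tasks can make pairwise disjoint choices.*

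*Proof.* By Haxell's theorem [Hax], it suffices that for each set $S$ of tasks, more than $(2k-1)(|S|-1)$ objects are needed to meet all their possible choices. A set meeting all these choices has total load at least $|S|$, so has size at least $2k|S|$. ∎

**Lemma 3.3 (Matching).** *Fix $k,c>0$. Let $\mathcal H$ be a hypergraph with $n^{O(1)}$ non-negatively weighted edges, of sizes between $2$ and $k$. Suppose that the total weight $z(v)$ at each vertex is at most $1+o(1)$, and that at each pair is at most $n^{-c}$. Given $n^{O(1)}$ functions $\omega:V(\mathcal H)\to[0,n^{1-c}]$, each with sum $O(n)$, some matching covers $\omega$-weight at least $\sum_v\omega(v)z(v)-o(n)$ for every $\omega$.*

*Proof.* We use the following case of [EGJ, Theorem 1.2]. Consider a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$ and $\Delta^{O(1)}$ edges. Given $\Delta^{O(1)}$ non-negative functions on its edges, each with total at least $\Delta^{3/2}$ times its maximum, some matching receives a $(1\pm o(1))/\Delta$ fraction of each total.

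Make $\mathcal H$ uniform with private dummy vertices, and keep each edge with probability $n^{c/2}$ times its weight. By Chernoff bounds, the result applies with $\Delta=(1+o(1))n^{c/2}$ to the functions $e\mapsto\omega(e)$ for which $\sum\omega z\ge n/\log n$. The other functions need nothing. ∎

**Lemma 3.4 (Template [M]).** *For large $r$ there is a bipartite graph of maximum degree at most $40$, with sides $X$ and $Y\cup Z$, where $|X|=3r$ and $|Y|=|Z|=2r$, such that $X$ has a perfect matching to $Y\cup Z'$ for every $r$-set $Z'\subseteq Z$.*

The last tool lets us treat all high-degree vertices of a forest as if they sat at one point. Suppose each forest in a family has between $1$ and $n^{0.01}$ vertices called *centres*, one of them *main*. Suppose the non-main centres are sorted into at most $n^{0.05}$ *classes*. The family is *clean* if every non-empty class has at least $n^{0.9}$ members. Repeatedly deleting the forests that meet a smaller class makes any family clean, at a cost of at most $n^{0.95}$ forests.

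**Lemma 3.5 (Centres).** *Let each forest of a clean family have a home in $V'\subseteq V$, where $|V'|\ge n/2$ and each point is home to at most $\log n$ forests. Then there are a partition of $V'$ into cells of size between $\sqrt n$ and $2\sqrt n$, and a class-preserving permutation $\tau$ of the centres fixing the main ones, with the following property. If each centre $x$ is placed at the home of $\tau(x)$, then the centres of a forest occupy distinct points in the cell of its home, and two forests share at most one point.*

*Proof.* Choose the cells at random. Whp each non-empty class has at least $n^{0.3}$ members with homes in each cell. Consider permutations $\tau$ that preserve classes and cells. For each non-main $x$, join the homes of $x$ and $\tau(x)$. This gives a multigraph of maximum degree at most $n^{0.02}$. Choose $\tau$ to minimise lexicographically its numbers of cycles of lengths $1,2,3,4$.

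Suppose a shortest cycle has length at most $4$ and contains the edge of $x$. Choose $y$ of the same class and cell whose edge is at distance at least $5$ from that of $x$, and exchange $\tau(x)$ and $\tau(y)$. The cycle is destroyed. A new cycle of length at most $4$ must use both new edges, so it merges two old cycles and is longer than the destroyed one. This is a contradiction. So there is no cycle of length at most $4$, which gives both claims. ∎

## 4 Preparing the forests

In Sections 4–6 we prove Lemma 2.1, with parameters
$$1/n\ll\sigma\ll\gamma\ll\rho\ll\alpha\ll\beta\ll\delta\ll\eta,\qquad K=\lceil1/\alpha\rceil .$$
Constants in $O$ and $\Omega$ depend only on $\eta$. Those in $O_\beta$ may depend on $\beta$ and the larger parameters, and similarly for other subscripts. Those in $O_*$ may depend on everything except $n$.

### 4.1 Sites, anchors and pieces

Delete isolated vertices and root each component at a vertex of maximum degree. The *centres* of a forest are its vertices of degree at least $n^{0.995}$, together with their lowest common ancestors. There are at most $4n^{0.005}$ of them, and any other vertex has at most one child that is a centre. A *port* is a non-centre whose parent is a centre. An edge is *inner* if it contains no centre. All but $o(n^2)$ light edges are inner, and all but $o(n^2)$ non-inner edges join a port to its parent.

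Deleting the leaves adjacent to centres would leave at least $\eta n^2/2$ edges. In any forest, the vertices of degree other than $2$ have total degree at most four times the number of leaves. So we can fix $\Omega(n^2)$ *sites*, all of one of the following types.

- **(L)** Non-root leaves whose parents are not centres. We may assume that all or none of the parents are ports.
- **(P)** Vertex-disjoint paths of length $11$ whose vertices all have degree $2$ and are not centres, ports or roots.

In each forest we *hold* an $\alpha$ fraction of the sites, rounded down. This means that for now we delete the leaf, or the interior of the path. The site is *attached* at its parent, or at its two ends. In case (P) we also hold $\lfloor1.5n\rfloor$ non-root *parity leaves*, at most two per forest.

Next we choose the *anchors* of each forest. Start with the centres, the vertices where something held is attached, and at most $n/K$ vertices whose removal leaves components of order at most $K$. Close this set under lowest common ancestors. Each remaining component now has at most one anchor above it and one below it. If there is one below, add its parent and the top vertex of the component, and also the path between these two if it has length at most $3$.

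This gives $O(\alpha)n$ anchors per forest. The remaining components are the *pieces*. A piece is adjacent to at most two anchors. If it is adjacent to two, then neither is a centre and their distance is at least $4$.

We will place the centres first, then the other anchors from the top down, then the pieces. For a non-centre $x$, let
$$d^*(x)=d(x)+\alpha^{-1}\cdot\#\{\text{held sites attached at }x\}.$$
For an anchor $x$, let $W(x)$ be the sum of $d^*$ over its non-centre neighbours that are placed later, plus $n$ for each parity leaf at $x$. Both $d^*$ and $W$ sum to $O(n)$ in each forest.

### 4.2 The model

A *density* is a function $V\to[0,\infty)$ with mean $1$. Suppose the centres have been placed and every other vertex $y$ has a density $\nu_y$. A port is *at* $v$ if its parent is. If each $y$ went independently to $u$ with probability $\nu_y(u)/n$, then port edges and inner edges would give $vu$ the load
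$$\mathrm{ld}(v,u)=\sum_{y\text{ port at }v}\frac{\nu_y(u)}n+\sum_{y\text{ port at }u}\frac{\nu_y(v)}n+\sum_{xy\text{ inner}}\frac{\nu_x(v)\nu_y(u)+\nu_x(u)\nu_y(v)}{n^2}.$$

**Lemma 4.1 (Model).** *We can partition $V$ into cells of size $\Theta(\sqrt n)$, assign each forest to a cell, place the centres, and choose densities $\nu_y=O(1)$ and a set $V_0$ of at most $n^{0.96}$ points, so that the following hold.*

- **(M1)** *Each cell has $O_*(\sqrt n)$ forests. The centres of a forest lie at distinct points of its cell, and edges between centres have distinct images. Each point carries at most $n^{0.01}$ centres. In total these have $O(n)$ ports, $O(\alpha n/\delta)$ neighbouring anchors and $W$-weight $O(n/\delta)$.*
- **(M2)** *$\mathrm{ld}(v,u)\le1+O(\delta)$ always, and $\mathrm{ld}(v,u)\ge1-O(\delta)$ unless $v,u\in V_0$.*
- **(M3)** *$\sum_{y\in T}\nu_y(u)\le(1-\Omega(1))n$ for all $T$ and $u$.*
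- **(M4)** *For some density $\nu_0=\Omega(1)$ there are $\Omega(n^2)$ sites, called boosters, that are not held, contain no anchor, and have density $\nu_0$ at every vertex. In case (L), the parents of the boosters and of $\Omega(\alpha n^2)$ held leaves have densities $\Omega(1)$.*

*Proof.* Choose main centres arbitrarily. Classify centres by their number of ports, their number of neighbouring anchors and their $W$-weight, each rounded down to zero or a power of $1+\delta$. Set aside at most $n^{0.95}$ *stray* forests so that the other forests with centres are clean.

Give the forests with fewer than $\delta n$ ports arbitrary homes, at most three per point. Take the others in decreasing order of their number of ports, and give each a home that so far has the fewest ports from such forests. Let $\lambda_vn$ be the final number at $v$. Each point is home to $O(1/\delta)$ forests. Apply Lemma 3.5, and spread the forests without centres evenly over the cells. There are now $(\lambda_v\pm O(\delta))n$ ports at $v$.

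Let $\mu=\min\lambda$. If $\max\lambda>1/2+\delta$, then the maximum is attained by at least two forests, and the last of them is no larger than the total it was added to. Hence $\max\lambda\le2\mu$ and $\mu>1/4$. Otherwise replace $\lambda$ by $\min(\lambda,1/2)$. In both cases let $\bar\lambda$ be the mean of $\lambda$ and put $s=1-2\bar\lambda$. There are $(s/2\pm O(\delta))n^2$ inner edges, so $s\ge\eta$.

*Suppose $\lambda\le1/2$.* Split the non-centres of each forest into sets of size at most $n^{0.999}$, with $o(n)$ edges between different sets. This can be done by isolating at most $n^{0.001}$ vertices. Independently give each set the density $(1-2\lambda)/s$ with probability $s/(1+s)$, and the density $1$ otherwise. The expected density is $\bar\nu=2(1-\lambda)/(1+s)\le2-\Omega(1)$. By Chernoff bounds, up to $O(\delta)$ we have
$$\mathrm{ld}(v,u)=\lambda_v\bar\nu(u)+\lambda_u\bar\nu(v)+\frac{s+(1-2\lambda_v)(1-2\lambda_u)}{1+s}=1 .$$
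Whp (M3) and (M4) also hold, with $\nu_0=1$. Put $\nu^v=\bar\nu$ for all $v$.

*Suppose $\mu\le\lambda\le2\mu$.* Let $\kappa n^2$ be the sum of $1/\lambda_v$ over all $v$ and all inner edges containing a port at $v$, and let $\psi=(\bar\lambda-\lambda)/(1+\kappa)$. Give the ports at $v$ the density $\nu^v=1+\psi/\lambda_v$, and all other vertices the density $1$. No two ports are adjacent, so up to $O(\delta)$ we have
$$\mathrm{ld}(v,u)=\lambda_v+\lambda_u+s+(1+\kappa)(\psi(v)+\psi(u))=1 .$$
Also $\kappa/(1+\kappa)\le\nu^v\le\bar\lambda/\mu\le2(1-s)$. This gives (M3). It gives (M4) too, since $\kappa=\Omega(1)$ if the parents in (L) are ports.

Finally we place the centres of the stray forests at distinct points $b$ with $\lambda_b\le\bar\lambda+\delta$. There are at least $\delta n$ such points, so we can greedily keep each forest within one cell and avoid used edges. Let $V_0$ be the set of points chosen.

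If the new centre at $b$ has $rn>0$ ports, put $\vartheta_b=r/(1-\lambda_b)\le1-\Omega(1)$. Give all ports at $b$ the density
$$\frac{\vartheta_b+(1-\vartheta_b)\lambda_b\nu^b}{\lambda_b+r},$$
which is a convex combination of $1$ and $\nu^b$. Put $\vartheta=0$ at all other points. Then multiply every density by $1-\vartheta$ and renormalise, by a factor $1+o(1)$. Only $o(n)$ forests have ports at $V_0$, so now $\mathrm{ld}(v,u)=1-\vartheta_v\vartheta_u\pm O(\delta)$. Properties (M3) and (M4) persist, and (M1) holds because $\tau$ preserves classes. ∎

### 4.3 Placing the anchors

Take the forests in turn. Place each non-centre anchor $x$ of $T$ at a point $\phi(x)=u$ with probability proportional to $\nu_x(u)$, subject to using no slot or edge twice and avoiding the cell of $T$. Then put each point not used by $T$ independently into $Z_1(T)$ or $Z_2(T)$, with probability $\beta$ each.

A point is *blocked* in $T$ if it carries an anchor of $T$ or lies in $Z_1(T)\cup Z_2(T)$. Let $S$ be the graph of used edges. Let $nD(v,u)$ be the number of ports at $v$ in whose forest $u$ is blocked, and put
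$$D^*(v,u)=D(v,u)+D(u,v)+1_{v,u\in V_0}.$$
In the next lemma $x$ ranges over non-centre anchors.

**Lemma 4.2 (Anchors).** *With probability at least $1/3$, the following hold for all forests $T$ and points $v\ne u$.*

- **(A1)** *$\Delta(S)\le\beta n$. Each point is blocked in $O(\beta)n$ forests, and each forest has $O(\beta)n$ blocked points.*
- **(A2)** *The anchors at any $O(\beta)n$ points have total $W$-weight at most $\delta n^2$.*
- **(A3)** *For any polynomially many functions $0\le\omega\le O(d^*)$ fixed in advance, $\sum_{\phi(x)=v}\omega(x)=n^{-1}\sum_x\omega(x)\nu_x(v)\pm O(\delta)n$.*
- **(A4)** *The $x$ at $v$ in whose forest $u$ is blocked have total $d^*$-weight $O(\beta)n$.*
- **(A5)** *The $x\in T$ placed in any one cell have total degree at most $n^{0.996}$. So do the $x$ at $v$ from the forests of any one cell.*
- **(A6)** *If $u$ is not blocked in $T$, then $\sum_{x\in T}d(x)D^*(\phi(x),u)=O(\beta)n$.*

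*Proof.* Each $x$ has at most two earlier neighbours. While $\Delta(S)\le\beta n$, it therefore goes to each permitted $u$ with conditional probability $(1\pm O(\beta))\nu_x(u)/n=O(1/n)$. We stop the process if this degree bound fails. By (M1) and Chernoff bounds, whp the anchors at each point have $O(\alpha n/\delta)$ neighbouring anchors, so we never stop.

Given the earlier forests, a point not carrying a centre of $T$ becomes blocked in $T$ with probability $O(\beta)$. The probability that this happens and a given $x$ goes to another given point is $O(\beta/n)$. As $d^*=O_*(n^{0.995})$, Chernoff bounds give (A1), (A4) and (A5).

Let $W_v$ be the $W$-weight at $v$. The centres contribute $O(n/\delta)$ to it. Each anchor has weight $O(n)$ and the total is $O(n^2)$, so $\mathbb E\sum_vW_v^2=O(n^3/\delta^2)$. By Markov's inequality and Cauchy–Schwarz, (A2) holds with probability at least $1/2$.

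If $v$ is not permitted for $x$, then $v$ is blocked in its forest, or lies in the cell of its forest, or is joined in $S$ to the image of an earlier neighbour of $x$. By (A1) and (A2), such $x$ have total $d^*$-weight $O(\delta)n^2$. So Chernoff bounds give (A3).

For (A6), split $D$ according to the forest $T'$ containing the ports. The forest $T$ itself contributes nothing. The forests before $T$, together with the term from $V_0$, give a bounded function of $\phi(x)$ with mean $O(\beta)$, known before $T$ is placed. Chernoff bounds handle this part.

The later forests contribute $\sum_{T'}c_{T'}1_{u\text{ blocked in }T'}$ through $D(\phi(x),u)$, where $c_{T'}\le n^{0.995}$ and $\sum c_{T'}=O(n)$. This is whp $O(\beta)n$, using (A5) for the forests with a centre at $u$. Finally, for each later $T'$, whp the $x\in T$ at points blocked in $T'$ have total degree $O(\beta)n$, again using (A5) for its centres. This bounds the contribution through $D(u,\phi(x))$. ∎

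By (A3) and (M4), $O(\alpha)n$ held sites are attached at each point, and in case (L) also $\Omega(\alpha)n$. By (A1), every row of $D^*$ has mean $O(\beta)$.

## 5 The absorber

### 5.1 The reserve

In case (L) put $R_0=\emptyset$. In case (P), for each $i\in[n-1]$ in turn we choose a new parity leaf that could be placed at either $i$ or $i+1$, using unblocked slots and unused edges. By (A1) and (A2), only $O(\delta)n$ parity leaves are unsuitable. We put both edges into $R_0$ and block both slots. We place the other parity leaves greedily at distinct points, adding their edges to $S$ and blocking their slots. As $W_v=O_*(n^{3/2})$, this uses $o(n)$ edges at each point. It does not affect (A1)–(A5) beyond constants, and (A6) is needed only in case (L).

Put each edge outside $S\cup R_0$ independently into at most one of $R_1,R_2,R_3,R_4$, with probabilities $p_1=\beta$, $p_2=\rho^2$, $p_3=\rho$ and $p_4=100\rho$. The *reserve* is $R=R_0\cup R_2\cup R_3$. Declare each held site *spare* with probability $\gamma$, and *absorbing* otherwise. Given the anchors, the sets $Z_i(T)$ are independent for different $T$. So by (A1), (A4) and Chernoff bounds we may assume the following.

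- **(R1)** For $i=1,2$ and any $T$, any three points have at least $\beta p_i^3n/4$ common $R_i$-neighbours in $Z_i(T)$.
- **(R2)** Let $U$ be a set of $O(1)$ points. A fraction at least $\beta^{|U|}/4$ of the absorbing sites have $U\subseteq Z_1(T)$, and likewise for the spare sites and $Z_2(T)$. In case (L) this also holds among the sites attached at any point outside $U$.
- **(R3)** There are $\Theta(\alpha\gamma n^2)$ spare sites, at most $\gamma n$ in each forest and at each point. In case (L) there are $\Omega(\alpha\gamma)n$ at each point.

To embed part of $T$ *randomly in $(R_i,Z_i)$* means to place its vertices in turn, each uniformly at a new point of $Z_i(T)$ joined in $R_i$ to its placed neighbours. By (R1) we have the following bound.

$(*)$ Suppose sites or pieces are embedded in this way, with at most $\vartheta n$ in each forest and at most $\vartheta n$ attached at each point, in expectation. Then all loads are $O_\beta(\vartheta)$ if $i=1$, and $O_\rho(\vartheta)$ if $i=2$.

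Let $m_0$ be $e(R)$ minus the number of edges in the spare sites and the unplaced parity leaves. Call $L$ *admissible* if $R_3\subseteq L\subseteq R$ and $e(L)=m_0$, and in case (P) all its degrees are even.

**Lemma 5.1 (Absorber).** *There is a graph $A$, edge-disjoint from $S\cup R$ and with $\Delta(A)=O(\beta)n$, such that the absorbing sites have $e(A)+m_0$ edges. For every admissible $L$ they can be embedded, using only the sets $Z_1(T)$, so as to decompose $A\cup L$.*

### 5.2 Absorbing with cycles

For case (P) we first build a graph $A_0$ and a family $\mathcal Q$ of cycles of length at most $8$, such that $A_0\cup L$ decomposes into members of $\mathcal Q$ for every $L\subseteq R$ with even degrees. We follow the steps of [K]. Working over $\mathbb F_2$ makes local decoders unnecessary.

1. *(Integral absorber)* Let $U=[\lceil\sqrt\rho\,n\rceil]$, and let $\pi:V\to U$ fix $U$ and have fibres of size $O(\rho^{-1/2})$. For $uv\in R$, let $C_{uv}$ be the sum modulo $2$ of the edges $uv$, $v\pi(v)$, $\pi(v)\pi(u)$ and $\pi(u)u$, ignoring loops. Let $\mathcal C$ consist of the non-empty $C_{uv}$ and the triangles $\{i,i+1,j\}\subseteq U$ with $j>i+1$.

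2. *(Splitting)* Form $C'$ from each $C\in\mathcal C$ by replacing every edge with a new path of length $2$. For each pair $xy$, list as $P_1,\dots,P_r$ the paths that replace $xy$, together with the edge $xy$ itself if it lies in $R$.

3. *(Elimination)* For each such list and each $i<r$, add two new paths $P_i',P_i''$ of length $2$ from $x$ to $y$.

Let $A_0$ be the union of all new paths. Let $\mathcal Q$ consist of the cycles $C'$ and all cycles of the forms $P_i\cup P_i'$, $P_i'\cup P_i''$, $P_i''\cup P_{i+1}'$ and $P_i''\cup P_{i+1}$.

Each point lies in $O(\sqrt\rho)n$ members of $\mathcal C$. So we can choose the new midpoints greedily, always taking a permitted point that has been chosen least often. This makes the new paths edge-disjoint from each other and from $S\cup R\cup R_1$, and makes each $C'$ a cycle. Each point lies in $O(\sqrt\rho)n$ members of $\mathcal Q$.

Now let $L\subseteq R$ have even degrees. Then $L+\sum_{uv\in L}C_{uv}$ is an even graph inside $U$. The triangles reduce it to an even subgraph of a path, which is empty. So $L=\sum_{C\in\mathcal S}C$ for some $\mathcal S\subseteq\mathcal C$.

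Use the cycles $C'$ with $C\notin\mathcal S$. In each list, an even number of the $P_i$ then remain to be covered, and we pair them consecutively. For a pair $P_i,P_j$ use
$$P_i\cup P_i',\quad P_i''\cup P_{i+1}',\quad\dots,\quad P_{j-1}''\cup P_j .$$
Cover all other added paths by the cycles $P_l'\cup P_l''$. This decomposes $A_0\cup L$.

### 5.3 Absorbing with paths

*Proof of Lemma 5.1 in case (P).* Pad $\mathcal Q$ with empty cycles so that its size $q$ is at least $e(A_0)+m_0$ and is $O(\sqrt\rho)n^2$. Take $q$ further empty cycles. Between these two families, take a $d_0$-regular bipartite multigraph $H$ with $e(X,X^c)\ge16\min(|X|,|X^c|)$ for all $X$. A union of $d_0$ random perfect matchings will do, for a large even constant $d_0$. Choose $c_Q\in\{d_0/2-1,d_0/2\}$ for $Q\in V(H)$ so that $\sum c_Q=e(H)-e(A_0)-m_0$.

The *gadget* of $Q$ has $d_0$ middle points, including $V(Q)$, and two hubs $a,b$ joined to all of them. It also has a cycle $Q^\circ$ of length $c_Q$ on middle points outside $Q$. We place the gadgets greedily as before. They are edge-disjoint from each other and from $S\cup R\cup R_1\cup A_0$, gadgets adjacent in $H$ are vertex-disjoint, and each point lies in $O(\sqrt\rho)n$ gadgets.

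Let $J$ be $Q^\circ$ or $Q^\circ\cup Q$, with its cycles directed. Take the path $axx^+b$ for each $x\in V(J)$, where $x^+$ follows $x$, and the path $axb$ for each other middle point $x$. These $d_0$ paths decompose the hub edges together with $J$, and exactly $e(J)$ of them have length $3$.

Each edge of $H$ is now a task. It chooses a uniformly random absorbing site for which $Z_1(T)$ contains both of its gadgets, and claims that site and all those slots. It then embeds three paths of length $2$ randomly in $(R_1,Z_1)$. They run from one end of the site to a hub of the first gadget, from its other hub to a hub of the second gadget, and from the last hub to the other end of the site.

Every absorbing site is also a task, which chooses a default embedding randomly in $(R_1,Z_1)$. By (R2) and $(*)$, all loads on sites, slots and edges are $O_\beta(\alpha)$. So Lemma 3.2 gives disjoint choices. We keep the default embeddings only for the unclaimed sites. Let $A$ consist of these embeddings, the connecting paths, the gadgets and $A_0$. Each claimed site has $11$ edges, of which six are on connecting paths, and the gadgets have $4e(H)$ hub edges. So the choice of the $c_Q$ gives the stated edge count.

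Given an admissible $L$, decompose $A_0\cup L$ into members of $\mathcal Q$. Let $f(Q)=c_Q+e(Q)$ if $Q$ is used, and $f(Q)=c_Q$ otherwise. Then $f$ sums to $e(H)$ and $|f-d_0/2|\le8$. By Lemma 3.1, $H$ has an orientation with out-degrees $f$. Route the site of each edge of $H$ along a path of length $3$ in the gadget of its tail, and one of length $2$ in the gadget of its head. This decomposes $A\cup L$. ∎

### 5.4 Absorbing with leaves

*Proof of Lemma 5.1 in case (L).* Write $m_0=\sum_{a\in V}f(a)$ with the $f(a)$ as equal as possible, and orient $R_4$ at random. For each point $a$, take the template of Lemma 3.4 with $r=\lceil2\rho n\rceil$. Label $d_R(a)$ vertices of $Z$ by the $R$-edges at $a$. Label $Y$ and $r-f(a)$ further vertices of $Z$ by distinct out-edges of $a$ in $R_4$, and delete the rest of $Z$.

Each vertex of $X$ is a task. Let $U$ be the set of far ends of the labels of its neighbours. The task chooses a uniformly random absorbing leaf at $a$ with $U\subseteq Z_1(T)$, and claims that leaf and those slots. By (R2), the load on a leaf is $O_\alpha(\rho)$. The same holds for a slot $(T,u)$, since by Chernoff bounds $O(\rho)n$ held leaves of $T$ are attached at $(R\cup R_4)$-neighbours of $u$. Add default embeddings as before and apply Lemma 3.2. Let $A$ consist of the labels from $R_4$ and the default embeddings of the unclaimed leaves.

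If $L$ is admissible then $|f(a)-d_L(a)/2|=O(\beta\rho)n$ for all $a$. Whp $R_3$ has at least $\rho n|X|/4$ edges leaving each set $X$ of at most $n/2$ points. So $L$ has an orientation with out-degrees $f$. At each $a$, the template matches the claimed leaves to the labels from $R_4$ and the $f(a)$ out-edges in $L$. ∎

## 6 Boost, nibble and cover

Let $G=K_n\setminus(S\cup R\cup A)$. Its complement has maximum degree $O(\beta)n$. By the choice of $m_0$, exactly $e(G)$ edges of the forests meet pieces. A *map* of a piece sends its vertices to unblocked points and all edges meeting it into $G$. We do not yet ask for injectivity.

**Lemma 6.1 (Boost).** *Each piece $P$ has a random map, with all probabilities $O_*(n^{-|P|})$, such that in total each edge of $G$ has load exactly $1$ and each slot has load at most $1$.*

*Proof.* From now on, identify a booster in case (P) with its sixth vertex. Place each piece from the top down, but with the boosters last. A vertex $y$ then has at most two placed neighbours, of which at most one is an anchor. A point is *allowed* if it is unblocked and joined in $G$ to their images. Choose an allowed $u$ with probability proportional to $\nu_y(u)$. This probability is $(1\pm O(\beta))\nu_y(u)/n$. A neighbour within the piece disallows any given point with probability $O(\beta)$.

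Let $E(v,u)$ be $1$ minus the load of $vu$ if $vu\in G$, and $0$ otherwise. Then $\sum E=0$. We compare the load of $vu\in G$ with $\mathrm{ld}(v,u)$.

- Edges that do not meet pieces contribute $O(\delta)$ to $\mathrm{ld}(v,u)$.
- Port edges contribute as in the model, except for a loss of $O(D(v,u)+D(u,v))$.
- Inner edges at anchors contribute as in the model up to $O(\delta)$, by (A3) and (A4).
- An edge within a piece contributes as in the model, unless $v$ or $u$ is blocked or is disallowed by an anchor. By (A1) and (A2), this affects $O(\delta)n^2$ edges.

So (M2) gives
$$-O(\delta)\le E\le O(\delta+D^*).\tag{1}$$
Let $b(v)$ be the expected number of boosters whose parent is at $v$. The same estimates and (M4) give $b(v)=\Theta(n)$.

Let $h:V^2\to\mathbb R$ have zero row sums and column means $H$. Consider a booster whose parent is at $v$. Add $(h(v,u)-\bar h)/b(v)$ to its probability of going to each allowed $u$, where $\bar h$ is the mean of $h(v,\cdot)$ over the allowed points. Note that $\bar h=O(\beta)\|h\|_\infty$. The loads change linearly in $h$, and their total is unchanged. Put $\chi=0$ in case (L) and $\chi=1$ in case (P). The load of $vu\in G$ changes by
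$$h(v,u)+h(u,v)+\chi\big(H(v)\nu_0(u)+H(u)\nu_0(v)\big)\pm O(\beta)\|h\|_\infty.\tag{2}$$
The first two terms come from the edges to parents. Here we use (A1) and (A4): in expectation, $u$ is allowed for all but $O(\beta)n$ boosters with parent at $v$. The next term comes from the edges to children in case (P). There the parent and child have joint density $(1\pm O(\beta))\nu_0\otimes\nu_0$ on unblocked points.

Given a symmetric $E$ with zero sum, let $H$ be its vector of row means divided by $1+\chi$, and put
$$h(v,u)=\tfrac12\Big(E(v,u)-\chi\big(H(v)\nu_0(u)+H(u)\nu_0(v)\big)-H(v)+H(u)\Big).$$
This has zero row sums and column means $H$, and it makes the main term of (2) equal to $E$. The remaining error has zero sum and supremum $O(\beta)\|E\|_\infty$. Repeating the correction gives a convergent series, whose sum $h$ makes every edge load exactly $1$.

By (1), the original $E$ has row means $O(\delta)$, so $h=E/2+O(\delta)$. Thus $-O(\delta)\le h\le O(\delta+D^*)$. As $\nu_0=\Omega(1)$, the new probabilities are non-negative and $O(1/n)$. The load of a slot increases by $O(\delta)$. For parents that are anchors this is (A6), and for other parents it follows from the row means of $D^*$. So (M3) completes the proof. ∎

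We cannot yet apply Lemma 3.3. If a centre of $T$ at $v$ has linear degree, then the edge $vu$ and the slot $(T,u)$ are used together with constant weight. We therefore settle these coincidences first.

**Lemma 6.2 (Nibble).** *Some of the pieces can be embedded by maps that use no edge or slot twice, so that the following hold, where $G'$ is the uncovered part of $G$.*

1. *$O(\sigma)n$ pieces are left in each forest, and $O(\sigma)n$ are left attached at each point.*
2. *$\Delta(G')=O(\sigma)n$.*
3. *For all $T$ and $u$, the non-centre anchors of $T$ at $G'$-neighbours of $u$ have total degree $O(\sigma)n$.*

*Proof.* Say that an edge joins the cells of its ends, and a slot $(T,u)$ joins the cells of $T$ and $u$. A *block* consists of all edges and slots joining a given pair of cells, possibly equal. For a centre of $T$ at $v$, call $\{vu,(T,u)\}$ a *link*. It lies within one block. The *items* of a map are its link, if the piece hangs from a centre, and the other edges and slots that it uses. A map is *good* if its items lie in distinct blocks, which makes it injective.

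Let $y(\ell)$ be the load of a link $\ell$ under Lemma 6.1. Each edge or slot lies in at most $2n^{0.01}$ links, so $(1-2\sigma)y+n^{-0.02}$ is a fractional matching between edges and slots. Independently in each block, choose a random matching with these marginals. Call its links *active*, and also the edges and slots that it misses.

Give each good map whose items are all active the weight
$$(1-2\sigma)\cdot\frac{\text{probability of the map}}{\prod_{\text{items}}\mathbb P(\text{item is active})}.$$
These maps form a hypergraph whose vertices are the pieces and the active items. Each weight is $O_*(n^{-|P|})$, with an extra factor $n^{0.02}$ if there is a link.

*Counting.* For this paragraph count each map with weight $n^{-|P|}$. The maps through a given piece or item $o$ have total $O_*(1)$. Now require them also to meet a given block not containing $o$. If this confines a further vertex of the piece to two cells, we gain a factor $n^{-1/2}$. Otherwise it prescribes the cell of the forest or of an adjacent anchor. If $o$ is the image of an edge within the piece, we again gain $n^{-1/2}$, as a cell has $O_*(\sqrt n)$ forests and $O(n^{3/2})$ attached pieces. The only other possibility involves an edge $vu$ from a non-centre anchor together with the slot $(T,u)$. There (A5) gives the bound $O_*(n^{-0.004})$, and the map has no link.

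The same count shows that maps that are not good contribute $o(1)$ at any piece, and at any edge joining different cells. Here we use that non-centre anchors avoid the cell of their forest, and that two anchors of a piece are at distance at least $4$.

*Concentration.* By the count, the weight at any pair of vertices of the hypergraph is $O_*(n^{-0.004})$. Condition on the block of $o$, if $o$ is an item. The effects of the other blocks on the total weight $z(o)$ have sum of squares $O_*(n^{-0.004})$. So by McDiarmid's inequality, whp $z(o)$ is within $o(1)$ of its conditional mean.

For a piece this mean is $1-2\sigma-o(1)$. For an active item it is at most $1$, by Lemma 6.1. For an edge of $G$ joining different cells, the conditional mean at the active item containing it has expectation $1-2\sigma-o(1)$, and depends only on its block.

Apply Lemma 3.3 with $c=0.003$. For (1), use the indicator functions of the relevant sets of pieces. For (2) and (3), give the active item containing $vu\in G$ the weight $1$, or the degree of the non-centre anchor of $T$ at $v$. By (A5) each block has weight at most $n^{0.996}$, so Chernoff bounds give $\sum\omega z\ge\sum\omega-O(\sigma)n$. The resulting matching is as required. ∎

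*Proof of Lemma 2.1.* Apply Lemmas 4.1, 4.2, 5.1 and 6.2. Consider the following tasks.

- Each remaining piece is embedded randomly in $(R_2,Z_2)$.
- Each spare site chooses a default embedding in the same way.
- In case (P), each $vu\in G'$ claims a uniformly random spare site with $v,u\in Z_2(T)$. It becomes the middle edge, and the rest is embedded randomly in $(R_2,Z_2)$.
- In case (L), each $vu\in G'$, with its ends ordered arbitrarily, claims a uniformly random spare leaf at $v$ with $u\in Z_2(T)$, and places it at $u$.

By (R2), (R3), $(*)$ and Lemma 6.2, all loads are $O_\rho(\gamma)+O_\gamma(\sigma)$. Part (3) of that lemma is what bounds the slot loads from the last kind of task. Each task uses $O(K)$ objects, so Lemma 3.2 gives disjoint choices. Keep the default embeddings only for the unclaimed sites. Now $G$ is covered, and all pieces and spare sites are embedded.

In case (P), moving the $i$th parity leaf changes the parity of the uncovered part of $R$ exactly at $i$ and $i+1$. So we can place these leaves to make all its degrees even. In both cases the uncovered edges now form $A\cup L$ with $R_3\subseteq L\subseteq R$, and only the absorbing sites remain. Counting edges gives $e(L)=m_0$, so Lemma 5.1 completes the decomposition. ∎

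## 7 Covering a small clique

In the heavy case, most points will carry large stars. The edges among the other points must be covered by a few exceptional trees, and the next lemma does this. A *fork* of $X\subseteq V(T)$ is a vertex outside $X$ with degree at least $3$ in the smallest subtree containing $X$. From now on, implied constants are absolute.

**Lemma 7.1 (Clique).** *There is $\varepsilon_0>0$ such that the following holds for large $n$. Given $k\le\varepsilon_0n$ trees, each with between $n/5$ and $n/2$ edges, there are sets $X_T\subseteq V(T)$ and injections $X_T\to[k]$ under which the forests $T[X_T]$ decompose $K_k$, with these properties.*

1. *Any vertex of degree at least $0.3n$ lies in $X_T$.*
2. *The trees can be ordered so that at each point used by $T$, the vertices of earlier trees have total degree at most $n/100$.*
3. *The trees are of two kinds. Those of the first kind have $O(k)$ forks in total. Those of the second kind have maximum degree less than $200k$. Each of them has at most $n^{0.02}$ vertices in $X_T$ with neighbours outside $X_T$, and each point receives at most $n^{0.02}$ such vertices.*

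*Proof.* Choose $\delta<10^{-3}$ so that Lemma 2.1 holds with $4\delta$ for $\eta=10^{-4}$, and let $\varepsilon_0\ll1/k_0\ll\delta$.

While some unused tree has maximum degree at least $200k$, put a vertex of maximum degree at a remaining point, and its neighbours of least degree at the other remaining points. Then discard that tree and the first point. The neighbours used have degree at most $n/(398k)$, so they contribute at most $n/398$ at each point. These trees come first in the order and have no forks. This gives (1).

Suppose $r$ trees and $r$ points remain. For (2) it suffices to cover $K_r$ so that the vertices placed at each point have total degree $O(k)$.

If $r\le k_0$, each tree has at least $n/(1000k)\ge3k_0$ non-leaves. Taking non-leaves of equal depth modulo $3$, each with one child, gives an induced matching of size $k_0$. As $K_r$ is a union of $r$ matchings, we are done.

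Now let $r>k_0$, and call a vertex *large* if its degree is at least $r^{0.99}$. Call a tree *starry* if at least $n/20$ of its leaves are adjacent to large vertices at least half of whose neighbours are leaves. Suppose a tree has $N$ large vertices and $g$ edges with no large end. At most $g+2N$ of its other edges contain no leaf. So a tree that is not starry has $n/5\le3g+5N+n/20$, and hence $g\ge n/25$.

*Case 1: at least $r/100$ trees are not starry.* Decompose each tree into subtrees with between $m$ and $3m$ edges, where $m=\lfloor\delta r/10\rfloor$. Call a vertex *shared* if it lies in more than one subtree. On average a subtree has fewer than two shared vertices, so at most $1\%$ have more than $200$. In a tree that is not starry, at least $1.5\%$ of the subtrees have no large end on at least a thirtieth of their edges.

In each tree choose $O(1)$ subtrees with at most $200$ shared vertices, and with the last property if the tree is not starry. Take between $(1/2+2\delta)r$ and $(1/2+3\delta)r$ edges in total. Let $Y$ be the set of their shared vertices. Form $X_T$ from their union by deleting the vertices of $Y$ that have degree less than $\delta r/|Y|$ in it, and then deleting isolated vertices.

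The forest $T[X_T]$ has at least $r/2$ edges and at most $(1/2+4\delta)r$ vertices, and $X_T$ has $O(1)$ forks. The degree in $T$ of each of its vertices is $O(k/r)$ times its degree in the forest.

Take these forests, starting with the trees that are not starry, until there are at least $\binom r2$ edges. Delete leaves from the last one to make the count exact. At least $10^{-4}r^2$ edges are light at scale $r$, so Lemma 2.1 decomposes $K_r$. The last forest has at most $k$ forks and adds degree less than $200k$ at each point. The others add $O(k)$. All trees are of the first kind.

*Case 2: at least $0.99r$ trees are starry.* In each of them take pairwise non-adjacent large vertices as in the definition, with at least $n/40$ leaves in total. Truncate these stars to at most $r/100$ leaves each. They then have sizes at least $r^{0.99}/2$ and total size at least $2r$. The degree of each centre is $O(k/r)$ times the size of its star.

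Add $o(r)$ dummy points, and split the points into parts $U_i,U_i'$ of size $b=\lceil\sqrt r\rceil$. For $i<j$, direct $U_i\to U_j\to U_i'\to U_j'\to U_i$. Allot $\lceil1.5b\rceil$ starry trees to each $i$. They will cover the edges leaving $U_i$, and with different stars those leaving $U_i'$. These two parts have disjoint out-neighbourhoods, so the two jobs do not interfere.

Let $Y$ be the out-neighbourhood of $U_i$, so $|Y|=(1/2-o(1))r$. Each allotted tree in turn takes stars of total size between $0.97|Y|$ and $|Y|$. It puts their centres at distinct points of $U_i$, with larger stars at points that have smaller totals so far. The totals always differ by at most $r/100$, so they finish between $|Y|$ and $r$. Discard leaves until they all equal $|Y|$.

The leaves now form a bipartite multigraph of maximum degree $|Y|$ between the trees and $U_i$. By König's theorem it has a proper edge-colouring with colour set $Y$. Place each leaf at its colour. Treat $U_i'$ in the same way.

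At least $r/5$ starry trees are unused. Cover each clique on $U_i\cup U_i'$ by one star from each point to the later points. We use each of these trees at most six times, and at most once per clique. Finally remove the vertices at dummy points, and then isolated vertices. The trees used in this case are of the second kind. ∎

## 8 The heavy case

*Proof of Lemma 2.2.* Let $\eta\ll\zeta\ll\varepsilon_0$. There are $t\ge n$ trees, and at most one of them is *small*, meaning that it has at most $(n-1)/4$ edges. A *broom* is a tree in which some vertex has at least $0.3n$ leaves. Any other tree has maximum degree at most $0.4n$.

In this section a *centre* is a big vertex $x$ with $\ell(x)\ge n^{0.98}$ leaves. Deleting the leaves at centres gives the *core* of a tree. If a tree has $g$ light edges, then its core has at most $2g+O(n^{0.99})$ vertices. So all but $3\sqrt\eta\,n$ cores have at most $\sqrt\eta\,n$ vertices.

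**Step 1: exceptional trees.** If $t\ge(1+\zeta)n$, put $\varepsilon=4\sqrt\eta$, $\xi=\zeta/5$ and $j=0$, and declare the small tree, if any, *homeless*.

Otherwise put $\varepsilon=3\zeta$ and $\xi=1/5$. If there are at most $n$ brooms, put $j=0$ and declare $t-n$ other trees homeless, including any small tree. If there are $n+j>n$ brooms, declare all other trees homeless, and *pair* the $2j$ smallest brooms consecutively by size. In all cases $\varepsilon\ll\xi$.

Consider the remaining trees whose cores have at most $\sqrt\eta\,n$ vertices, and choose a main centre in each. For a non-main centre $x$, let $\tilde w_x$ be its proportion of the leaves at the centres of its tree, rounded down to a multiple of $n^{-0.04}$. Define $\tilde w$ at the main centre so that it sums to $1$ in each tree. Classify centres by $\tilde w_x$, by $\lfloor e(T)/\varepsilon n\rfloor$, and by their core degree up to a factor of $2$. Clean this family, and call its trees *regular*.

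The $k$ trees that are not homeless, paired or regular are *single*. At most $\varepsilon n$ trees are not regular. Partition $V=B_1\cup B_2\cup V'$ with $|B_1|=k$ and $|B_2|=j$.

Take the regular trees in decreasing order of size, and give each a home in $V'$ with the fewest edges so far. Let $\Lambda_an$ be the final total at $a$. Every point of $V'$ is home to between one and five trees, and $\Lambda$ has mean $1/2\pm O(\varepsilon)$. We claim that
$$\max\Lambda-\min\Lambda\le1/2-\xi.\tag{3}$$
This is clear if the maximum is attained by one tree. That always happens when $t<(1+\zeta)n$, as there are then exactly $|V'|$ regular trees. Otherwise the difference is at most $e(T)/n$ for some $T$ that is not among the $|V'|$ largest. At least $\zeta n-1$ regular trees are not among these, so $|V'|e(T)\le(1/2-\zeta/4+o(1))n^2$, which gives (3).

Place the centres of the regular trees by Lemma 3.5. If $x$ is at $a$ and $\tau(x)$ lies in $T'$, put $w_x=\tilde w_xe(T')/(\Lambda_an)$. Then $w$ sums to exactly $1$ at each point of $V'$, and to at most $1$ in each tree. Moreover
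$$w_x=\Omega(n^{-0.02}),\qquad\ell(x)=(\Lambda_a\pm O(\varepsilon))w_xn.\tag{4}$$
The centres at each point have total core degree $O(\varepsilon)n$.

**Step 2: the edges within $B_1\cup B_2$.** Cover the clique on $B_1$ with the single trees, using Lemma 7.1.

Glue each pair of brooms at their vertices of maximum degree, and put the glued vertices at distinct points of $B_2$. Call $(n-1)/2-e(T)$ the *deficit* of a broom $T$. The brooms have total deficit at least $j(n-1)/2$, and each pair has less than $(n-1)/2$. Removing the $j-l$ smallest pairs therefore leaves deficit at least $l(n-1)/2$ among at most $1.1n$ brooms. So any $l$ pairs have deficit at least $l^2/2$.

By Lemma 3.1 there is a tournament on $B_2$ in which each in-degree is at most the deficit of the pair. Put leaves of each glued vertex on its out-neighbours and on all of $B_1$. At most $|V'|$ vertices of each glued tree remain.

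**Step 3: everything but the leaves at regular centres.** Consider the homeless trees, the glued trees and the single trees of the first kind. Add to their placed sets all vertices of degree at least $\sqrt\varepsilon n$, and then all forks. There are $O(\sqrt\varepsilon)n$ new vertices in total, each of degree at most $0.4n$. Place them greedily at distinct points $a\in V'$ with $\Lambda_a\le0.51$, avoiding used edges. Let $I$ be the set of these points and put $V''=V'\setminus I$.

Split the cells evenly into three zones $U_0,U_1,U_2$, indexed modulo $3$. We place the remaining core vertices of a regular tree with home in $U_i$ in $U_{i+1}\cap V''$. We place the remaining vertices of the other trees in $V''$, except for the leaves at glued vertices. We always choose a permitted point at which the vertices so placed have least total degree, counting core degrees for regular trees.

These degrees sum to $O(\varepsilon)n^2$, and each is at most $\sqrt\varepsilon n$. So as long as $n/10$ points are permitted, each point of $V''$ meets $O(\sqrt\varepsilon)n$ used edges. The following order ensures this.

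- First place the forks of the regular trees and of the single trees of the second kind, allowing at most $n^{0.03}$ per point. Each has $O(n^{0.02})$ placed neighbours, and each of these has at most $n^{0.1}$ used edges to $V''$.
- Every remaining component now has at most two edges to placed vertices. So it can be ordered with at most two earlier neighbours per vertex. Complete the regular cores.
- Complete the other trees one at a time, keeping the order of Lemma 7.1. The current tree occupies at most $(n+1)/2$ points. At the image of each neighbour, other trees have used at most $n/50$ edges to $V''$.

Finally put the remaining leaves of each glued vertex at points of $V'$ not used by its tree. This adds at most $j$ edges at each point of $V'$.

**Step 4: the leaves at regular centres.** For each $u\in V$ we define a function $\pi_u$ that assigns to each $a\in V'$ a centre at $a$, all from different trees. On the cell containing $u$, if any, let $\pi_u(a)$ be the main centre of a fixed tree with home $a$. On every other cell, $w$ is a fractional matching between points and trees that saturates the points. There we take a random matching with $\mathbb P(\pi_u(a)=x)=w_x$, independently for each $u$ and each cell.

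We may *give* an uncovered edge $au$ to the centre $\pi_u(a)$, by placing one of its leaves at $u$. This option is *valid* if the core of its tree does not use $u$. Using valid options never repeats a slot.

Every uncovered edge has a valid option. For edges meeting $B_1\cup B_2$ this holds because the regular cores avoid that set. For edges between cells it follows from the choice of zones. For edges within a cell it holds because the centres of two trees share at most one point.

Let $\Gamma$ be the graph on the centres at $V''$ that joins $\pi_u(a)$ to $\pi_a(u)$ whenever $au$ is uncovered, joins different cells, and has two valid options.

Fix a centre $x$ at $a$. The core of its tree uses at most $\varepsilon n$ points. Since $\pi_a$ uses each tree at most once, the option $\pi_a(u)$ is invalid for $O(\sqrt\varepsilon)n$ points $u$. Conditioning on $\pi_a$, Chernoff bounds give the following whp.

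- The centre $x$ is an option for $(1\pm o(1))w_xn$ edges.
- All but $O(\sqrt\varepsilon)w_xn$ of them lead to $V''$, join different cells and have two valid options.
- The number already covered is $O(\sqrt\varepsilon)w_xn$ if $a\in V''$, and at most $0.41w_xn$ if $a\in I$.

Postpone the edges represented in $\Gamma$, and the edges from $I$ to $V''$ with two valid options. Give every other uncovered edge to any valid option. Each centre at $I$ has received $O(\sqrt\varepsilon)w_xn$ edges, has at least $0.58w_xn$ postponed edges, and needs at most $0.52w_xn$ in total by (4). So it can take exactly what it still needs. Give the other edges at $I$ to their options in $V''$.

A centre $x$ at $a\in V''$ now needs $f(x)=(\Lambda_a\pm O(\sqrt\varepsilon))w_xn$ more edges, and $d_\Gamma(x)=(1\pm O(\sqrt\varepsilon))w_xn$. Counting edges shows that $f$ sums to $e(\Gamma)$. It remains to orient $\Gamma$ with out-degrees $f$.

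For $X\subseteq V(\Gamma)$ write $z=w(X)$. Ignoring validity, $e(X)$ has mean at most $z^2/2$. It depends on $O(n^{3/2})$ independent matchings, each with effect $O(\sqrt n)$. By McDiarmid's inequality it exceeds $z^2/2+n^{1.8}$ with probability $\exp(-\Omega(n^{1.1}))$. There are only $\exp(O(n^{1.01}))$ sets $X$. For $z\le n^{0.9}$ we use instead $e(X)\le|X|^2=O(n^{0.04}z^2)$. So we may assume that
$$e(X)\le z^2/2+o(n)z\qquad\text{for all }X.$$

Let $z\le n/2$. By (3), the $w$-weighted mean of $\Lambda$ over $X$ differs from $1/2$ by at most $(1-z/n)(1/2-\xi)+O(\sqrt\varepsilon)$. Therefore
$$z^2/2+\xi nz/3\le f(X)\le nz-z^2/2-\xi nz/3 .$$
Hence $e(X)\le f(X)\le d_\Gamma(X)-e(X)$. These are the conditions of Lemma 3.1 for $X$ and for its complement. One of any two complementary sets has weight at most $n/2$, so the orientation exists. This proves Lemma 2.2, and with it Theorem 1.1. ∎
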